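\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\newcommand{\Pl}{P_{\log}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spec}{Spec}

\title{Symplectic singularities and codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A normal variety has symplectic singularities, in the sense of
A.~Beauville \cite{B}, if its smooth part carries a symplectic form
which has no poles on a resolution. Much is now known about such
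varieties. D.~Kaledin \cite{K} showed that they have finitely many
symplectic leaves and split formally along each leaf. His prediction
that they are locally conical was proved by C.~Xu and Z.~Zhuang
\cite{XZ}, after work of Y.~Namikawa and Y.~Odaka \cite{NO}, and Odaka
\cite{O} showed that the cones are hyperk\"ahler.

To apply these theorems one must first verify the condition on poles,
and usually no resolution is at hand. Kaledin discusses the difficulty
after \cite[Theorem 2.5]{K}. What one can check in examples is that the
singularities of codimension two are Du Val. The extension theorems he
quotes need more: smoothness in codimension three \cite{SS,F}, or
rational singularities everywhere \cite{N}.

\bigskip

We prove that the check in codimension two is enough
(Theorem~\ref{th.1}). No Cohen--Macaulay hypothesis is needed. It
follows that, for a normal variety with symplectic smooth part, having
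symplectic singularities is a topological property: it holds exactly
when the local fundamental groups of the smooth part are finite. More
generally, for any normal Poisson variety which is generically
symplectic, both log terminality and log canonicity are decided in
codimension two (Theorem~\ref{th.2}). We also obtain a converse to
Kaledin's theorem that symplectic varieties are holonomic and locally
exact (Theorem~\ref{th.3}).

Our other result concerns the stratification. Leaves of codimension two
satisfy an analogue of Krull's principal ideal theorem: the closure of
such a leaf cuts every other leaf closure in codimension at most two
(Theorem~\ref{krull}).

\bigskip

The closest earlier result is due to S.~G.~Park \cite{P}, building on
\cite{GKKP,KS}. He shows that any $2$-form on the smooth part extends if
the non-rational locus has codimension at least four, or at least three
when the variety is Du Bois. What Theorem~\ref{th.1} adds is the
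exclusion of codimension three without any hypothesis. The main step,
Theorem~\ref{main}(a), uses that the form is closed. It adapts to
non-isolated singularities, and to forms with poles, an argument of
D.~van Straten and J.~Steenbrink \cite{SS} for isolated singularities.

These results fall short of the main question left open in \cite{K},
the conjecture on the integral cohomology of fibers of symplectic
resolutions, which we do not settle. We also could not extend
Theorem~\ref{krull} to leaves of higher codimension; see
Remark~\ref{serre}.

Section 1 fixes the language and recalls the results we use. Section 2
contains the criteria and their proofs. Section 3, which is independent
of Section 2, treats intersections of leaves.

\section{Generalities on poles of forms.}

Varieties are integral and of finite type over $\C$, and resolutions are
projective. Let $X$ be a normal variety of dimension $n$, and let
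$\omega$ be a rational $p$-form on $X$.

\begin{defn}
Let $G$ be a prime divisor over $X$. The form $\omega$ is {\em regular},
resp.\ {\em logarithmic}, along $G$ if it lies in $\Omega^p$, resp.\ in
$\Omega^p(\log G)$, at the generic point of $G$. We denote by
$P(\omega)\subset X$, resp.\ $\Pl(\omega)\subset X$, the union of the
centers of all $G$ along which $\omega$ is not regular, resp.\ not
logarithmic.
\end{defn}

Choose a resolution $r:\wt X\to X$ and a simple normal crossing divisor
$E\subset\wt X$ containing the poles of $\omega$. A section of
$\Omega^p_{\wt X}$ is regular along every divisor over $\wt X$, and a
section of $\Omega^p_{\wt X}(\log E)$ is logarithmic along every such
divisor. So it suffices to let $G$ run over the components of $E$. In
particular, the sets $\Pl(\omega)\subset P(\omega)$ are closed.

Suppose now that $n=2m$, and that $X$ has a generically non-degenerate
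Poisson bivector $\Theta$. Its inverse is a closed rational $2$-form
$\Omega$. The {\em degeneracy divisor} $D$ is the divisor of zeros of
$\Theta^m$. We have $K_X+D\sim0$, with generator $\Omega^m$. The variety
$X$ is {\em symplectic} when $P(\Omega)$ is empty.

\begin{lemma}\label{loci}
The set $P(\Omega)$ is the locus where $(X,D)$ is not klt, and
$\Pl(\Omega)$ is the locus where $(X,D)$ is not log canonical.
\end{lemma}

\begin{proof}
The discrepancy of a divisor $G$ is the order of $\Omega^m$ along $G$.
It is non-negative if $\Omega$ is regular along $G$, and at least $-1$
if $\Omega$ is logarithmic along $G$.

Conversely, let $(X,D)$ be log canonical. Then $D$ is reduced. Up to a
constant, $\Omega$ is the contraction of $\Theta^{m-1}$ with $\Omega^m$,
so it has at most simple poles along $D$. Being closed, it is
logarithmic there. By \cite[Theorem 1.5]{GKKP}, a form on a log
canonical pair which is logarithmic along $D$, and has no other poles in
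codimension one, has only logarithmic poles on a log resolution, and all
of them lie over the non-klt locus. This proves both remaining
inclusions.
\end{proof}

We will need Steenbrink's vanishing theorem in its dual form.

\begin{lemma}\label{van}
Let $T$ be a normal affine variety of dimension $d$ over a finitely
generated extension $K$ of $\C$. Let $\Delta\subsetneq T$ be a closed
subset with smooth complement. Let $r:\wt T\to T$ be a resolution which
is an isomorphism over $T\setminus\Delta$, and such that
$E=r^{-1}(\Delta)$ is a simple normal crossing divisor. Then for the
fiber $F$ over any closed point $z\in T$,
$$
H^i_F\bigl(\wt T,\Omega^q_{\wt T/K}(\log E)\bigr)=0
\qquad\text{whenever } i+q<d.
$$
\end{lemma}

\begin{proof}
By formal duality (see \cite[Appendix]{GKK}), this group is dual to the
completed stalk at $z$ of
$$
R^{d-i}r_*\bigl(\Omega^{d-q}_{\wt T/K}(\log E)(-E)\bigr).
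$$
By \cite[Theorem 2]{S}, the sheaf $R^ar_*(\Omega^b(\log E)(-E))$
vanishes for $a+b>d$. The theorem is stated over $\C$, but vanishing can
be checked after base change to $\overline K\cong\C$.
\end{proof}

\section{Recognizing symplectic singularities.}

\subsection{Statements.}

We say that $X$ is {\em Du Val in codimension two} if each of its
two-dimensional local rings is regular or a rational double point.

\begin{theorem}\label{th.1}
Let $X$ be a normal variety with a closed non-degenerate $2$-form on its
smooth part $X^{reg}$. The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ has symplectic singularities.
\item[(ii)] $X$ is Du Val in codimension two.
\item[(iii)] $R^1r_*\OO_{\wt X}=0$ for a resolution $r:\wt X\to X$.
\item[(iv)] For every $x\in X$, the intersection of $X^{reg}$ with a
small ball around $x$ has finite fundamental group.
\end{enumerate}
\end{theorem}

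Thus condition (ii) alone forces $X$ to be Cohen--Macaulay, to have
finitely many symplectic leaves \cite{K}, and to be locally conical
\cite{XZ}. For Poisson structures which may degenerate along a divisor,
the statement is as follows.

\begin{theorem}\label{th.2}
Let $X$ be a normal, generically non-degenerate Poisson variety with
degeneracy divisor $D$. Every irreducible component of the non-klt locus
of $(X,D)$ has codimension at most two. The same holds for the locus
where $(X,D)$ is not log canonical.
\end{theorem}

\begin{corr}\label{cor}
(a) If a normal variety has symplectic smooth part, then its singular
locus has no component of codimension three.

(b) Let $X$ be a smooth, generically non-degenerate Poisson variety.
Assume that $D$ is reduced, and has normal crossings outside a subset of
codimension at least three in $X$. Then $(X,D)$ is log canonical, and
$\Theta$ vanishes to order at most two at every point.
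\end{corr}

Recall from \cite{K} that a Poisson variety is {\em holonomic} if all
its integral Poisson subschemes are generically non-degenerate. It is
{\em locally exact} if each completed local ring at a closed point has a
derivation $\xi$ with $\xi\{a,b\}=\{a,b\}+\{\xi a,b\}+\{a,\xi b\}$.
Symplectic varieties have both properties. Kaledin observed that the
converse fails for surfaces. One condition in codimension two repairs it
in all dimensions.

\begin{theorem}\label{th.3}
A normal Poisson variety is symplectic if and only if it is holonomic,
locally exact, and log canonical in codimension two.
\end{theorem}

All of these will follow from a statement about closed forms, in which
non-degeneracy plays no role.

\begin{theorem}\label{main}
Let $\omega$ be a closed rational $p$-form on a normal variety $X$.

(a) Every irreducible component of $\Pl(\omega)$ has codimension at most
$p$.

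(b) If $p=2$, the same is true for $P(\omega)$.
\end{theorem}

\begin{remark}
Closedness is essential. On the affine cone over a smooth surface of
degree $e\geq5$ in $\PP^3$, contract the generator of the canonical
sheaf with the Euler field. The resulting $2$-form has negative weight
$4-e$, so the set $\Pl$ is the vertex, which has codimension three.
\end{remark}

\subsection{Poles of higher order.}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $n=\dim X$, and suppose that $Z$ is a component of $\Pl(\omega)$ of
codimension $d>p$. Shrinking $X$, we may assume that $X$ is affine and
$\Pl(\omega)=Z$. Choose a divisor $\Delta\subset X$ which contains $Z$,
the singular locus, and the poles of $\omega$. Let $r:\wt X\to X$ be a
resolution which is an isomorphism over $X\setminus\Delta$, and such
that $E=r^{-1}(\Delta)$ has simple normal crossings.

Choose a map $t:X\to\A^{n-d}$ whose restriction to $Z$ is dominant. Let
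$K$ be the function field of $\A^{n-d}$, and let $T$ and $\wt T$ be the
generic fibers of $X$ and $\wt X$. Then $T$ has dimension $d$ over $K$,
and $Z\cap T$ is a single closed point $z$. Put $F=r^{-1}(z)\subset\wt
T$. Denote by $\mathcal A^\bullet$ the restriction to $\wt T$ of the
logarithmic de Rham complex $\Omega^\bullet_{\wt X/\C}(\log E)$, and
consider the spectral sequence
\begin{equation}\label{ss}
E_1^{q,i}=H^i_F(\wt T,\mathcal A^q)\ \Longrightarrow\
\mathbb H^{q+i}_F(\wt T,\mathcal A^\bullet)
\end{equation}
in the Zariski topology. It has three properties.

First, $E_1^{q,0}=0$ for all $q$, because $\mathcal A^q$ is locally
free.

Second, $E_1^{q,i}=0$ for $q+i<d$. Indeed, $\mathcal A^q$ has a finite
filtration with quotients
$$
\Omega^j_{K/\C}\otimes_K\Omega^{q-j}_{\wt T/K}(\log E),\qquad j\geq0,
$$
and Lemma~\ref{van} applies to each of them.

Third, the limit of \eqref{ss} is zero. To see this, let $E'$ be an
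effective divisor supported on $E$, and let $G$ be a component which has
multiplicity $a>0$ in $E'$. Choose local coordinates adapted to $E$,
with $G=\{w=0\}$. On the quotient complex
$$
\mathcal A^\bullet(E')/\mathcal A^\bullet(E'-G)
$$
the Lie derivative along $w\,\partial/\partial w$ is multiplication by
$-a$. It is homotopic to zero by the Cartan formula, so the quotient is
acyclic. Hence $\mathcal A^\bullet$ is quasi-isomorphic to
$\mathcal A^\bullet(*E)$. The terms of the latter complex are direct
images under the affine embedding $\wt T\setminus E\to\wt T$. Since
$F\subset E$, they have no local cohomology along $F$.

Now $\omega$ is a section of $\mathcal A^p$ over $\wt T\setminus F$. The
obstruction to extending it across $F$ is a class $c\in E_1^{p,1}$. We
have $d_1c=0$ because $\omega$ is closed, and the higher differentials
of $c$ vanish by the first property. By the third property, $c$ becomes
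a boundary on some page. But every differential with target $E^{p,1}$
starts in total degree $p<d$, and so is zero by the second property.
Therefore $c=0$. Thus $\omega$ is logarithmic along all the components
of $E$ which dominate $Z$, a contradiction.
\end{proof}

\subsection{Residues.}

It remains to remove logarithmic poles. Here we use the analytic
topology.

\begin{lemma}\label{top}
Let $r:\wt X\to X$ be a resolution, let $Z\subset X$ be a closed subset
of codimension at least three, and put $F=r^{-1}(Z)$. Then the
restriction map $H^2(\wt X,\C)\to H^2(\wt X\setminus F,\C)$ is
surjective.
\end{lemma}

\begin{proof}
By the decomposition theorem \cite{BBD}, $Rr_*\C$ is a direct sum of
shifted intersection complexes. Let $\mathcal K$ be one of them. It has
irreducible support $S$, and on a dense open subset of $S$ it is a local
system placed in some degree $a$. We must show that
$\mathbb H^2(X,\mathcal K)\to\mathbb H^2(X\setminus Z,\mathcal K)$ is
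onto. This is clear if $S\subset Z$. Otherwise, the cosupport condition
for intersection complexes gives
$$
\mathbb H^i_Z(X,\mathcal K)=0\qquad\text{for } i\leq a+\codim(S\cap Z,S),
$$
and it suffices to check that the right-hand bound is at least $3$.

If $S=X$, then $a=0$ and this is our assumption. If $S$ has codimension
$c>0$, the general fiber of $r$ over $S$ has dimension at most $c-1$. So
every summand with support $S$ is placed in degree at most $2c-2$. By
Verdier duality, one such summand is placed in degree $2c-a$. Hence
$a\geq2$, while $\codim(S\cap Z,S)\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Suppose that $Z$ is a component of $P(\omega)$ of codimension $d\geq3$.
We may assume that $X$ is affine and $P(\omega)=Z$. The set
$\Pl(\omega)$ lies in $Z$, so it is empty by part (a). Choose a
resolution $r:\wt X\to X$ for which $F=r^{-1}(Z)$ is a simple normal
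crossing divisor. Then $\omega$ is a closed section of
$\Omega^2_{\wt X}(\log F)$.

\smallskip\noindent
{\em Step 1: the residues are exact.}
By Lemma~\ref{top}, $\omega$ has period zero on every $2$-cycle in
$\wt X\setminus F$ which bounds in $\wt X$. The double residue of
$\omega$ along the intersection of two components of $F$ is locally
constant. Up to a factor, it is the period over a small torus, so it
vanishes. Hence the residue $\rho_i$ along each component $F_i$ is a
regular closed $1$-form on $F_i$.

Any loop in $F_i$ can be moved off the other components. The period of
$\rho_i$ over this loop is, up to a factor, the period of $\omega$ over
the boundary of a thin tube around it. So it vanishes too, and
$\rho_i=dh_i$ for a holomorphic function $h_i$ on $F_i$.

\smallskip\noindent
{\em Step 2: the residues vanish.}
We use negativity of exceptional curves, as in \cite{GKKP}. Choose
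$t:X\to\A^{n-d}$ which is dominant on $Z$, and a general intersection
$V\subset\wt X$ of $d-2$ very ample divisors. Replace $X$ by a small
analytic neighborhood of a general point of $Z$, so that $t$ maps $X$ to
a ball $B$ and identifies $Z$ with $B$. Let $F_i$ now denote the
components of $F$ over this neighborhood.

By generic smoothness, each $F_i\to B$ is smooth and proper with
connected fibers. Likewise, $V\to B$ is a smooth family of surfaces, and
each $C_i=F_i\cap V$ is a smooth proper family of curves over $B$. In a
fiber $V_b$, these curves have no common components and are contracted
by the generically finite map $r|_{V_b}$. So the matrix $(C_i\cdot C_j)$
of their intersection numbers in $V_b$ is negative definite.

The function $h_i$ is constant on the fibers of $F_i\to B$. Thus
$\rho_i=t^*\beta_i$ for a holomorphic $1$-form $\beta_i$ on $B$. If
$f_i$ are local equations of the $F_i$, then
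$$
\omega-\sum_i\frac{df_i}{f_i}\wedge t^*\beta_i
$$
has no residues, and hence is regular. Comparing these forms on
overlaps, we get
$$
\sum_i c_1(\OO(F_i))\wedge t^*\beta_i=0
\qquad\text{in } H^1(\wt X,\Omega^2_{\wt X}).
$$
Restrict this equality to $C_j$ and integrate over the fibers of $C_j\to
B$. The result is $\sum_i(C_i\cdot C_j)\beta_i=0$ for every $j$. Hence
all the $\beta_i$ vanish and $\omega$ is regular, a contradiction.
\end{proof}

\subsection{Proofs.}

\begin{proof}[Proof of Theorem~\ref{th.2}]
Combine Lemma~\ref{loci} with Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.1}]
Since $X$ is normal, the form defines a Poisson structure on $X$ with
$D=0$, and $K_X$ is trivial. Du Val points are klt. So under (ii), the
non-klt locus has codimension at least three. It is then empty by
Theorem~\ref{th.2}, and Lemma~\ref{loci} gives (i).

Symplectic singularities are canonical and rational \cite{B}, so (i)
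implies (iii). It also implies (iv), by Braun's theorem that this local
fundamental group is finite for every klt singularity \cite{Br}.

A rational surface singularity with trivial canonical sheaf is Du Val.
So (iii) implies (ii), by localizing at points of codimension two.

Finally, assume (iv). Let $S$ be a component of the singular locus of
codimension two, and let $x\in S$ be a general point. Take a general
local projection $X\to\A^{n-2}$, and let $\Sigma$ be the germ of its
fiber at $x$. This is a normal surface germ. By Thom's isotopy lemma,
$X^{reg}$ is homeomorphic near $x$ to the product of $\Sigma\setminus x$
and a ball. So $\Sigma$ has finite local fundamental group. By
\cite{Bri} it is a quotient singularity, hence rational. By generic base
change, $R^1r_*\OO_{\wt X}$ vanishes at the generic point of $S$, and
(ii) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
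Near a general point of a component of codimension three, the variety
would be symplectic by Theorem~\ref{th.1}. But the singular locus of a
symplectic variety is a union of finitely many even-dimensional leaves
\cite[Theorem 2.3]{K}. This proves (a).

In (b), the pair is log canonical in codimension two, hence everywhere.
In particular, the multiplicity of $D$ at any point is at most $\dim
X=2m$. If $\Theta$ vanishes to order $k$ at the point, this multiplicity
is at least $km$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th.3}]
The conditions are necessary by \cite[Theorem 2.5]{K}, and because
symplectic singularities are canonical.

Conversely, assume that they hold. The smooth part of $X$ is symplectic
by \cite[Lemma 1.4]{K}, so it suffices to verify condition (ii) of
Theorem~\ref{th.1}. Let $x$ be a general point of a codimension two
component of the singular locus. By \cite[Proposition 3.3]{K}, the
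completion of $X$ at $x$ is the Poisson product of a smooth symplectic
germ and an exact holonomic surface germ $\Sigma$. This germ is normal
and log canonical, since $X$ is so at $x$.

Let $\Omega_\Sigma$ be its symplectic form, and let $\xi$ be the
derivation given by exactness. By the Cartan formula,
$\Omega_\Sigma=\pm\,d\beta$, where $\beta$ is the contraction of $\xi$
with $\Omega_\Sigma$. The field $\xi$ lifts to the canonical log
resolution of $\Sigma$, and is tangent to the exceptional curves. The
form $\Omega_\Sigma$ has logarithmic poles there, hence so does $\beta$.
The residue of $\beta$ along an exceptional curve is a regular function
on a complete curve, so it is constant. Therefore $d\beta$ has no
residues. Thus $\Omega_\Sigma$ is regular on the resolution, and
$\Sigma$ is Du Val.
\end{proof}

\subsection{An example.}

Without a condition in codimension two, even the finiteness of the set
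of leaves can fail. Let $Z$ be a smooth ample divisor in an abelian
threefold. We have an exact sequence
$$
0\to T_Z\to\OO_Z^{\oplus3}\to K_Z\to0,
$$
with $K_Z$ ample, and $\Omega^1_Z\cong T_Z\otimes K_Z$. Let $W$ be the
bundle of lines in $T_Z\oplus K_Z^{-1}$. It is the union of the
cotangent bundle $T^*Z$ and the divisor $W_\infty$ of lines in $T_Z$.

The line bundle $\OO_W(1)$ is globally generated, because
$\Omega^1_Z\oplus K_Z$ is. Let $W\to X$ be the associated contraction
onto a normal projective variety. A contracted curve maps finitely to
$Z$, and the tautological line is trivial on it. This line has no
non-zero map to $K_Z^{-1}$, so the curve lies in $W_\infty$. On
$W_\infty$, the bundle $\OO_W(1)$ is pulled back under the natural map
to $\PP^2$, whose fibers are canonical curves of $Z$. Hence $X$ is the
disjoint union of $T^*Z$ and a surface $S$, and the smooth part of $X$
is symplectic.

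On $T^*Z$ the Poisson bivector is
$\sum\partial/\partial p_i\wedge\partial/\partial x_i$. The fiberwise
translations $\partial/\partial p_i$ vanish along $W_\infty$, so the
bracket of any two local functions on $X$ vanishes on $S$. Thus every
point of $S$ is a symplectic leaf.

\section{Intersections of leaves.}

On a singular variety, a Weil divisor may meet a subvariety in large
codimension. For leaves of a symplectic variety, where the smallest
possible codimension is two, the analogous phenomenon does not occur.

\begin{theorem}\label{krull}
Let $X$ be a symplectic variety, and let $S\subset X$ be the closure of
a leaf of codimension two. Let $Y\not\subset S$ be the closure of any
leaf. Then every irreducible component of $Y\cap S$ has codimension
exactly two in $Y$.
\end{theorem}

We use three results of \cite{K} about a symplectic variety.
\begin{enumerate}
\item Its irreducible Poisson subvarieties are exactly the leaf closures
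(Theorem 2.3).
\item The normalization of a leaf closure is a symplectic variety, with
the form given by the induced Poisson structure (Theorem 2.5).
\item The restriction of the symplectic form to a subvariety of a
resolution is generically pulled back from the image of that subvariety
(Lemma 2.9, which rests on an idea of J.~Wierzba).
\end{enumerate}

\begin{proof}
We may assume that $X$ is affine. At the generic point of $S$ it has a
Du Val singularity, so there is a crepant divisor $E$ with center $S$.
By \cite[Corollary 1.4.3]{BCHM}, some projective birational morphism to
$X$ has $E$ as its only exceptional divisor. Passing to the ample model
of $-E$ over $X$, which exists by finite generation \cite{BCHM}, we
obtain such a morphism $g:X'\to X$ with $X'$ normal and with $-E$ a
$g$-ample $\mathbb Q$-Cartier divisor.

Every curve contracted by $g$ has negative intersection with $E$, and so
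lies in $E$. The fibers of $g$ are connected. Hence $g$ is an
isomorphism over $X\setminus S$, and
\begin{equation}\label{full}
g^{-1}(S)=E
\end{equation}
as sets. Since $g$ is crepant, $X'$ is again a symplectic variety.

The strict transform of $Y$ is a Poisson subvariety of $X'$. Let $Y'$ be
its normalization, and let $Y^\nu$ be the normalization of $Y$. Both are
symplectic varieties. The projective birational map $Y'\to Y^\nu$
identifies their symplectic forms.

Let $Z$ be a component of $Y\cap S$. It is a proper Poisson subvariety of
$Y$, so $\dim Z\leq\dim Y-2$. By \eqref{full}, the preimage of $Y\cap S$
in $Y'$ is the preimage of the $\mathbb Q$-Cartier divisor $E$, so it
has pure codimension one. Since $Y'\to Y$ is surjective, some prime
divisor $G\subset Y'$ maps onto $Z$.

At a general point of $G$, the variety $Y'$ is smooth and its form is
non-degenerate. So the restriction of the form to $G$ has rank $\dim
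Y-2$. On the other hand, apply the third result above to a resolution of
$Y^\nu$ which dominates $Y'$. It shows that this restriction is
generically pulled back from the image of $G$ in $Y^\nu$. That image has
dimension $\dim Z$. Hence $\dim Y-2\leq\dim Z$.
\end{proof}

\begin{corr}
Let $Y$ be a leaf closure in a symplectic variety, and let
$S_1,\dots,S_k$ be closures of leaves of codimension two.

(a) Every component of $Y\cap S_1\cap\dots\cap S_k$ has codimension at
most $2k$ in $Y$.

(b) If $Y$ contains no leaf of dimension $\dim Y-2$, then each $S_i$
either contains $Y$ or is disjoint from it.
\end{corr}

\begin{proof}
The components of an intersection of leaf closures are leaf closures. So
(a) follows from Theorem~\ref{krull} by induction on $k$, and (b) is
immediate.
\end{proof}

For example, let $O$ be a nilpotent orbit in a semisimple Lie algebra,
and let $O'\subset\overline O$ be an orbit of codimension two. Then
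$\overline{O'}$ contains every orbit $O''\subset\overline O$ whose
boundary has codimension at least four in $\overline{O''}$. Indeed, the
normalization of $\overline O$ is a conical symplectic variety \cite{B}.
Leaf closures in it which lie over $\overline{O'}$ and $\overline{O''}$
both contain the vertex, so part (b) applies.

\begin{remark}\label{serre}
It is natural to ask whether every component $Z$ of the intersection of
two leaf closures $Y_1$ and $Y_2$ satisfies
$$
\codim Z\leq\codim Y_1+\codim Y_2.
$$
In view of \cite{O}, this would be a singular analogue of Frankel's
intersection theorem for positively curved manifolds.
Theorem~\ref{krull} is the case $\codim Y_1=2$. The proof does not cover
the other cases, because leaves of higher codimension are not centers of
crepant divisors.
\end{remark}

\end{document}
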